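\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hn}{\mathcal H^{n-1}}

\begin{document}

\title[Heat content with Robin boundary conditions]{Optimizing the Robin heat content with respect to the domain and the boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, among bounded Lipschitz sets of given volume in $\R^n$, the ball is the unique maximizer of the Robin heat content, at every positive time and for every positive Robin parameter. This contains the Faber--Krahn and Saint-Venant inequalities for the Robin Laplacian, and it comes with a stability estimate of sharp order. More strongly, every such set cools at least as fast as the ball for a suitable Robin coefficient which is nowhere larger than that of the ball and has the same total mass. The same coefficient gives a Faber--Krahn inequality for the $p$-Laplacian for all $p>1$.
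\end{abstract}

\maketitle

{\bf Keywords:} Robin boundary conditions, heat content, isoperimetric inequality, $p$-Laplacian

\smallskip

{\bf MSC 2020: 35K20, 49Q10 (35P15, 35P30)}

\section{\bf Introduction}

The Faber--Krahn inequality says that the ball has the smallest first Dirichlet eigenvalue among sets of given volume. Its counterpart for a constant positive Robin parameter is due to Bossel \cite{Bos} in the plane and to Daners \cite{Dan} in every dimension. It was extended to the $p$-Laplacian in \cite{BD,DF} and to the torsional rigidity in \cite{BG}, and quantitative forms are given in \cite{BFNT,BGN,NTV}. One can also let the Robin coefficient vary. Kova\v r\'ik \cite{Kov} for $p=2$, and Della Pietra, Gavitone and Kova\v r\'ik \cite{DGK} for all $p>1$, optimized
\begin{equation}\label{ell}
\ell_1(\sigma,\Omega)=\inf_{u\in W^{1,p}(\Omega)\setminus\{0\}}
\frac{\int_\Omega|\nabla u|^p\,dx+\int_{\de\Omega}\sigma|u|^p\,d\Hn}{\int_\Omega|u|^p\,dx}
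\end{equation}
over the class $\Sigma_m(\de\Omega)$ of nonnegative functions $\sigma$ with $\int_{\de\Omega}\sigma\,d\Hn=m$. On a ball the maximizer is constant. Other constraints on $\sigma$ are considered in \cite{BBN,CU,CNT}.

\smallskip

For $p=2$ these results describe the cooling of a body, either in its final stage or on average over time. In this paper we study the cooling at each fixed time. Let $u$ solve
\begin{equation}\label{heat}
\left\{
\begin{array}{ll}
\de_t u=\Delta u &\text{in } ]0,\infty[\,\times\Omega,\\[.1cm]
\de_\nu u+\sigma u=0 &\text{on } ]0,\infty[\,\times\de\Omega,\\[.1cm]
u(0,\cdot)=1 &\text{in }\Omega,
\end{array}
\right.
\qquad\text{and set}\qquad Q(t;\sigma,\Omega)=\int_\Omega u(t,x)\,dx .
\end{equation}
We ask whether the ball $B$ with $|B|=|\Omega|$ maximizes the heat content $Q$. Under Dirichlet conditions this is a classical consequence of symmetrization \cite{Ban,BLL,BS}. Symmetrization can increase the Robin energy, however, and those proofs do not carry over. The closest substitute we know is the comparison theorem of Alvino, Nitsch and Trombetti \cite{ANT}, which concerns the stationary Poisson equation. To our knowledge the question for \eqref{heat} has been open, even in the plane.

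We answer it affirmatively. For every constant $\beta>0$ and every $t>0$,
\begin{equation}\label{main1}
Q(t;\beta,\Omega)\le Q(t;\beta,B),
\end{equation}
with equality only if $\Omega$ is a ball, see Theorem \ref{thm-const}. Letting $t\to\infty$ gives the Bossel--Daners inequality, integrating in $t$ gives the Saint-Venant inequality of \cite{BG}, and letting $t\to0$ gives back the isoperimetric inequality. On the right-hand side of \eqref{main1} one may even replace $\beta$ by $(1+c_n\alpha(\Omega)^2)\beta$, where $\alpha$ is the Fraenkel asymmetry and $c_n>0$ depends only on the dimension. The exponent $2$ is optimal.

In \eqref{main1} the coefficient has a larger total mass on $\de\Omega$ than on $\de B$. It turns out that this excess is not needed. We construct a function $\eta$ on $\de\Omega$, depending only on $\Omega$, with $0\le\eta\le1$ and $\int_{\de\Omega}\eta\,d\Hn=\Hn(\de B)$, such that
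\begin{equation}\label{main2}
Q(t;\beta\eta,\Omega)\le Q(t;\beta,B)
\qquad\text{and}\qquad
\ell_1(\beta\eta,\Omega)\ge\ell_1(\beta,B)
\end{equation}
for all $t>0$, $\beta>0$ and $p>1$, see Theorems \ref{thm-weight}, \ref{thm-comp} and \ref{thm-p}. Consequently the ball remains optimal if each set is given the coefficient in $\Sigma_m$ which cools it best, see Theorem \ref{thm-mass}.

The proof has two ingredients. The first is an isoperimetric inequality in which $\de\Omega$ is counted with the weight $\eta$. We obtain it by adapting the uncrossing argument from the theory of submodular functions \cite{Ed}. The second is a monotonicity formula. If $v$ is the temperature of the ball and $u^\sharp$ is the Schwarz rearrangement of $u$, then
\[
s\mapsto\int_B\frac{v(T-s,y)}{v(s,y)}\,u^\sharp(s,y)^2\,dy
\]
is nonincreasing on $[0,T/2]$, and its values at the endpoints are the two heat contents at time $T$. This quantity has the form of a relative entropy in the sense of \cite{MMP}. We estimate its derivative on level sets, in the spirit of \cite{Bos,Dan} and of parabolic symmetrization \cite{Ban,MR}.

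Section \ref{sec-prelim} collects the standard facts we use. The weight is constructed in Section \ref{sec-weight}, and the comparison with the ball is proved in Section \ref{sec-comp}. In Section \ref{sec-est} we derive the inequalities announced above and discuss their sharpness.

\section{\bf Notation and preliminaries}\label{sec-prelim}

In what follows $n\ge2$ and $\Omega\subset\R^n$ is a bounded open set with Lipschitz boundary, not necessarily connected. We denote by $B_r$ the ball of radius $r$ centered at the origin, and by $B=B_R$ the one with $|B|=|\Omega|$. We put $A(r)=\Hn(\de B_r)$, so that $rA(r)=n|B_r|$. Radial functions are identified with functions of $r=|y|$.

\subsection{Sets of finite perimeter}
Let $E\subset\Omega$ have finite perimeter $P(E)$. We write $P(E;\Omega)$ for its perimeter in $\Omega$ and define $r_E\in[0,R]$ by $|B_{r_E}|=|E|$. The trace of $\chi_E$ on $\de\Omega$ is the characteristic function of a set, which we call $\de_eE$. Up to $\Hn$-null sets, $\de_e$ commutes with finite unions and intersections. Moreover
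\begin{gather}
P(E)=P(E;\Omega)+\Hn(\de_eE),\label{split}\\
P(E\cup F;\Omega)+P(E\cap F;\Omega)\le P(E;\Omega)+P(F;\Omega).\label{submod}
\end{gather}
If $u\in W^{1,1}(\Omega)$, then for a.e.\ $\tau$ the set $\{u>\tau\}$ has finite perimeter, and $\de_e\{u>\tau\}$ is the set where the trace of $u$ exceeds $\tau$. For these facts and for the coarea formula see \cite[Ch.~2--3]{AFP}.

For $|E|>0$ the Fraenkel asymmetry is $\alpha(E)=\min_x|E\triangle(x+B_{r_E})|/|E|\le2$. By \cite{FMP} there is $\kappa_n>0$, depending only on $n$, such that
\begin{equation}\label{iso}
P(E)\ge\big(1+\kappa_n\alpha(E)^2\big)A(r_E).
\end{equation}

\subsection{Rearrangements}
For a measurable function $u$ on $\Omega$ and $\tau\ge0$, define $\rho(\tau)=\rho_u(\tau)$ by $|B_{\rho(\tau)}|=|\{|u|>\tau\}|$. The Schwarz rearrangement $u^\sharp$ is the nonnegative radial function on $B$ with $\{u^\sharp>\tau\}=B_{\rho(\tau)}$. The map $u\mapsto u^\sharp$ is a contraction in $L^2$, and the Hardy--Littlewood inequality $\int_\Omega u_1u_2\le\int_Bu_1^\sharp u_2^\sharp$ holds, see \cite[Ch.~3]{LL}.

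If $X\in C^1([0,R])$ and $X(0)=0$, we set
\[
DX=X'+\frac{n-1}{r}X .
\]
Then $X(r)A(r)=\int_{B_r}DX\,dy$. Hence, by Fubini's theorem, for $u\in L^p(\Omega)$ we have
\begin{equation}\label{layer}
\int_0^\infty p\,\tau^{p-1}X(\rho(\tau))A(\rho(\tau))\,d\tau=\int_B(u^\sharp)^p\,DX\,dy .
\end{equation}

\subsection{The heat content}
For $0\le\sigma\in L^\infty(\de\Omega)$ let $H_\sigma$ be the Robin Laplacian, that is, the self-adjoint operator in $L^2(\Omega)$ determined by
\begin{equation}\label{weak}
\int_\Omega\varphi\,H_\sigma u\,dx=\int_\Omega\nabla u\cdot\nabla\varphi\,dx+\int_{\de\Omega}\sigma u\varphi\,d\Hn
\qquad\forall\,\varphi\in W^{1,2}(\Omega).
\end{equation}
If $0\le f\le1$ and $\sigma_1\le\sigma_2$, then $0\le e^{-tH_{\sigma_2}}f\le e^{-tH_{\sigma_1}}f\le1$, see \cite[Ch.~2 and 4]{Ou}. For $t>0$ the map $t\mapsto e^{-tH_\sigma}f$ is smooth with values in the domain of $H_\sigma$. Being a solution of the heat equation, $e^{-tH_\sigma}f$ is real analytic in $x\in\Omega$. We define
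\[
Q(t;\sigma,\Omega)=\int_\Omega e^{-tH_\sigma}1\,dx .
\]
For unbounded $\sigma$ we take the decreasing limit of $Q(t;\min\{\sigma,k\},\Omega)$ as $k\to\infty$.

For bounded $\sigma$, the function $1$ lies in the form domain and is not orthogonal to a nonnegative first eigenfunction. The spectral theorem therefore gives, with $p=2$ in \eqref{ell},
\begin{equation}\label{limits}
\lim_{t\to0}\frac{|\Omega|-Q(t;\sigma,\Omega)}{t}=\int_{\de\Omega}\sigma\,d\Hn,
\qquad
\lim_{t\to\infty}\frac{\log Q(t;\sigma,\Omega)}{t}=-\ell_1(\sigma,\Omega).
\end{equation}

\section{\bf Optimization with respect to $\sigma$: isoperimetric weights}\label{sec-weight}

We say that a nonnegative $\eta\in L^\infty(\de\Omega)$ is an \emph{isoperimetric weight} if
\begin{equation}\label{weight}
\int_{\de_eE}\eta\,d\Hn+\frac{r_E}{R}\,P(E;\Omega)\ \ge\ \frac nR\,|E|=\frac{r_E}{R}\,A(r_E)
\end{equation}
for every $E\subset\Omega$ of finite perimeter. The choice $E=\Omega$ shows that such a weight has mass at least $P(B)$. In this section we show that this value is attained.

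We will apply \eqref{weight} in the following form. If $\sigma=\beta\eta$ with $\beta>0$, then
\begin{equation}\label{weight2}
\int_{\de_eE}\sigma\,d\Hn+b\,P(E;\Omega)\ge b\,A(r_E)\qquad\text{whenever }\ 0\le b\le\frac{\beta\, r_E}{R}.
\end{equation}
Indeed, this inequality is affine in $b$ and holds at both endpoints.

\begin{lemma}\label{lem-theta}
Let $c_n=\min\{\kappa_n/4,\,1/(8n)\}$. Then the constant
\[
\theta=\big(1+c_n\alpha(\Omega)^2\big)^{-1}
\]
is an isoperimetric weight.
\end{lemma}

\begin{proof}
By \eqref{split}, the left-hand side of \eqref{weight} is at least $\min\{\theta,r_E/R\}P(E)$. If $r_E\le\theta R$, the isoperimetric inequality gives the claim.

Let $r_E>\theta R$. Then $|\Omega\setminus E|\le(1-\theta^n)|\Omega|\le nc_n\alpha(\Omega)^2|\Omega|$. We compare $\Omega$ with the ball of radius $R$ concentric to a ball which realizes $\alpha(E)$. This gives
\[
\alpha(\Omega)\le\alpha(E)+\frac{2|\Omega\setminus E|}{|\Omega|}\le\alpha(E)+2nc_n\alpha(\Omega)^2\le\alpha(E)+\frac{\alpha(\Omega)}2 .
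\]
Thus $\kappa_n\alpha(E)^2\ge c_n\alpha(\Omega)^2$, and \eqref{iso} yields $\theta P(E)\ge A(r_E)$. Since $r_E\le R$, this proves \eqref{weight}.
\end{proof}

\begin{theo}\label{thm-weight}
There exists an isoperimetric weight $\eta$ such that
\[
0\le\eta\le\theta\le1\qquad\text{and}\qquad\int_{\de\Omega}\eta\,d\Hn=P(B).
\]
\end{theo}

\begin{proof}
The isoperimetric weights bounded by $\theta$ form a weakly$^*$ compact subset of $L^\infty(\de\Omega)$, which is nonempty by Lemma \ref{lem-theta}. Let $\eta$ minimize the integral over this set. For $r\ge0$ put
\[
J_r(E)=\int_{\de_eE}\eta\,d\Hn+\frac rR\,P(E;\Omega)-\frac nR\,|E|,\qquad J(E)=J_{r_E}(E).
\]
Then $J_r(E)$ is nondecreasing in $r$, and it is nonnegative for $r\ge r_E$.

\medskip

{\bf Claim 1.} For any sets $E_1,\dots,E_N\subset\Omega$ of finite perimeter,
\begin{equation}\label{uncross}
\int_{\bigcup_k\de_eE_k}\eta\,d\Hn\le P(B)+\sum_{k}J(E_k).
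\end{equation}

Write $r_k=r_{E_k}$, number the sets so that $r_1\ge\dots\ge r_N$, and let $U_k=E_1\cup\dots\cup E_k$. For $k\ge2$, inequality \eqref{submod} gives
\[
J_{r_k}(U_k)\le J_{r_k}(U_{k-1})+J_{r_k}(E_k)-J_{r_k}(U_{k-1}\cap E_k)\le J_{r_{k-1}}(U_{k-1})+J(E_k).
\]
In the last step we used $r_k\le r_{k-1}$ and $|U_{k-1}\cap E_k|\le|E_k|$. By induction,
\[
J_0(U_N)\le J_{r_N}(U_N)\le\sum_kJ(E_k).
\]
Since $n|U_N|/R\le P(B)$, this proves \eqref{uncross}. By monotone convergence, \eqref{uncross} also holds for countable families.

\medskip

{\bf Claim 2.} For each $\eps>0$ there is an at most countable family $\{E_k\}$ such that the sets $\de_eE_k$ cover almost all of $\{\eta>\eps\}$ and $\sum_kJ(E_k)\le\eps P(\Omega)$.

Consider the sets $S\subset\{\eta>\eps\}$ of positive $\Hn$-measure for which some $E$ satisfies $S\subset\de_eE$ and $J(E)\le\eps\Hn(S)$. Take a maximal disjoint family $\{S_k\}$ of such sets, with corresponding sets $E_k$. It is at most countable, and $\sum_kJ(E_k)\le\eps P(\Omega)$.

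Suppose that $S=\{\eta>\eps\}\setminus\bigcup_kS_k$ has positive measure. The function $\eta-\eps\chi_S$ lies between $0$ and $\theta$ and has a smaller integral than $\eta$, so it violates \eqref{weight} for some $E$. This means that
\[
0\le J(E)<\eps\,\Hn(S\cap\de_eE).
\]
Then $S\cap\de_eE$ can be added to the family, which contradicts maximality.

\medskip

The two claims give $\int_{\de\Omega}\eta\,d\Hn\le P(B)+2\eps P(\Omega)$ for every $\eps>0$. The opposite bound by $P(B)$ was noted after \eqref{weight}.
\end{proof}

\section{\bf Optimization with respect to $\Omega$: comparison with the ball}\label{sec-comp}

\subsection{The radial solution}
Fix $\beta>0$ and let $v$ solve \eqref{heat} in $B$ with $\sigma=\beta$. This function is radial and smooth on $]0,\infty[\,\times\overline B$. Since $v\le1$, the semigroup property shows that $v$ is nonincreasing in $t$. Comparison with the first eigenfunction, which is positive on $\overline B$, shows that $v$ is bounded away from zero on bounded time intervals. In terms of
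\[
g(t,r)=-\frac{\de_rv(t,r)}{v(t,r)}
\]
the heat equation reads
\begin{equation}\label{logv}
\de_t\log v=g^2-Dg .
\end{equation}

\begin{lemma}\label{lem-rad}
If $0<t\le t'$ and $0\le r\le R$, then
\[
0\le g(t,r)\le g(t',r)\le\frac{\beta r}{R}.
\]
\end{lemma}

\begin{proof}
We first make the initial and boundary conditions compatible. Let $\beta_\eps(t)$ be smooth and nondecreasing, equal to $0$ for $t\le\eps/2$ and to $\beta$ for $t\ge\eps$. Let $v_\eps$ solve \eqref{heat} in $B$ with coefficient $\beta_\eps(t)$. All compatibility conditions hold, so $v_\eps$ is smooth on $[0,\infty[\,\times\overline B$, see \cite[Ch.~IV, \S5]{LSU}. It is radial, and $v\le v_\eps\le1$ by comparison. In particular $v_\eps(\eps,\cdot)\to1$ in $L^2(B)$. Since $v_\eps(t)=e^{-(t-\eps)H_\beta}v_\eps(\eps)$ for $t>\eps$, we get $v_\eps(t)\to v(t)$ in $C^1(\overline B)$ for each $t>0$. It is therefore enough to prove the lemma for $g_\eps=-\de_rv_\eps/v_\eps$.

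Differentiating \eqref{logv} for $v_\eps$, we see that $g_\eps$ solves
\begin{equation}\label{burgers}
\de_tg=\de_r(Dg-g^2),
\end{equation}
with $g_\eps(0,r)=0$, $g_\eps(t,0)=0$ and $g_\eps(t,R)=\beta_\eps(t)$. If $g_1$ is a subsolution and $g_2$ a supersolution of \eqref{burgers}, both smooth on $[0,T]\times[0,R]$, then $d=g_1-g_2$ satisfies
\[
\de_td\le\de_r^2d+\Big(\frac{n-1}r-g_1-g_2\Big)\de_rd-\Big(\frac{n-1}{r^2}+\de_r(g_1+g_2)\Big)d .
\]
For $K>\sup|\de_r(g_1+g_2)|$, the function $e^{-Kt}d$ cannot have a positive maximum at a point with $t>0$ and $0<r<R$. Hence $g_1\le g_2$ everywhere, provided this holds on the parabolic boundary.

The function $0$ solves \eqref{burgers}, and $\beta r/R$ is a supersolution because $D(\beta r/R)$ is constant. Thus $0\le g_\eps\le\beta r/R$. Finally, for $\delta>0$ the solution $g_\eps(\cdot+\delta,\cdot)$ dominates $g_\eps$ on the parabolic boundary, and hence everywhere.
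\end{proof}

\subsection{The monotonicity formula}
We can now prove the comparison theorem. It holds for arbitrary initial data.

\begin{theo}\label{thm-comp}
Let $\eta$ be an isoperimetric weight, let $\beta>0$ and put $\sigma=\beta\eta$. Then for every $T>0$ and every real $f\in L^2(\Omega)$,
\begin{equation}\label{general}
\int_\Omega f\,e^{-TH_\sigma}f\,dx\le\int_Bv(T,y)\,f^\sharp(y)^2\,dy .
\end{equation}
In particular, $Q(T;\beta\eta,\Omega)\le Q(T;\beta,B)$.
\end{theo}

\begin{proof}
Write $H=H_\sigma$. Replacing $f$ by $|f|$ does not decrease the left-hand side of \eqref{general}. Both sides are continuous in $L^2(\Omega)$ and homogeneous of degree two. We may therefore assume that $c\le f\le1$ for some $c>0$.

Put $u(s)=e^{-sH}f$ and, for $0<s\le T/2$,
\[
W(s,r)=\frac{v(T-s,r)}{v(s,r)},\qquad a=g(s,r),\qquad b=g(T-s,r).
\]
Then $0<W\le1$, and by Lemma \ref{lem-rad},
\begin{equation}\label{ab}
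0\le a\le b\le\frac{\beta r}R,\qquad\de_rW=-(b-a)W\le0 .
\end{equation}
Equation \eqref{logv} gives $\de_s\log W=D(a+b)-a^2-b^2$. In view of \eqref{ab}, this can be written as
\begin{equation}\label{Ws}
\de_sW=D\big((a+b)W\big)-2a^2W .
\end{equation}
Define
\[
F(s)=\int_BW(s,|y|)\,u^\sharp(s,y)^2\,dy .
\]
As $s\to0$, $F(s)$ tends to the right-hand side of \eqref{general}. On the other hand $W(T/2,\cdot)=1$, so $F(T/2)=\|u(T/2)\|_{L^2}^2$ is the left-hand side. Since rearrangement is a contraction in $L^2$, the function $F$ is locally Lipschitz on $]0,T/2]$. It thus suffices to show that $F'(s)\le0$ at every $s\in\,]0,T/2[$ where $F$ is differentiable.

Fix such an $s$. We write $u=u(s,\cdot)$, $\rho=\rho_u$ and $M=\sup_\Omega u$.

\medskip

{\bf Claim 1.} The level sets of $u$ have measure zero, $\rho$ is absolutely continuous on $[0,M]$, and
\begin{equation}\label{rho}
A(\rho(\tau))\,|\rho'(\tau)|=\int_{\{u=\tau\}}\frac{d\Hn}{|\nabla u|}\qquad\text{for a.e. }\tau\in\,]0,M[ .
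\end{equation}

Let $\Omega'$ be a component of $\Omega$. Taking $E=\Omega'$ in \eqref{weight} gives $\int_{\de\Omega'}\sigma\,d\Hn>0$. If $u$ were constant on $\Omega'$, then $Hu=0$ there, and \eqref{weak} with $\varphi=\chi_{\Omega'}$ would force the constant to be zero. This is impossible, because
\[
\int_{\Omega'}u\,dx\ge c\int_\Omega\chi_{\Omega'}\,e^{-sH}\chi_{\Omega'}\,dx>0 .
\]
By analyticity, the critical set and the level sets of $u$ therefore have measure zero. The coarea formula now shows that $\tau\mapsto|\{u>\tau\}|$ is absolutely continuous and that \eqref{rho} holds. Finally, $\rho$ is continuous and monotone on $[0,M]$ and locally absolutely continuous on $[0,M[$, so it is absolutely continuous on $[0,M]$.

\medskip

{\bf Claim 2.} With $\psi(\tau)=\tau\,W(s,\rho(\tau))$ we have
\[
F'(s)=\int_B(u^\sharp)^2\,\de_sW\,dy-2\int_\Omega\psi(u)\,Hu\,dx .
\]

By Claim 1, $\rho(u^\sharp(y))=|y|$. Hence for every bounded Borel function $\Phi$,
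\begin{equation}\label{equi}
\int_\Omega\Phi(u,\rho(u))\,dx=\int_B\Phi(u^\sharp,|y|)\,dy=\int_0^M\Phi(\tau,\rho)\,A(\rho)|\rho'|\,d\tau .
\end{equation}
For $s'$ near $s$ let
\[
\widetilde F(s')=\int_\Omega W\big(s',\rho(u(s,x))\big)\,u(s',x)^2\,dx .
\]
By \eqref{equi} and \eqref{ab}, the Schwarz rearrangement of the first factor is $W(s',\cdot)$. The Hardy--Littlewood inequality gives $\widetilde F\le F$, and \eqref{equi} gives $\widetilde F(s)=F(s)$. Therefore $F'(s)=\widetilde F'(s)$, which is the claim.

\medskip

{\bf Claim 3.} We have $\displaystyle 2\int_\Omega\psi(u)\,Hu\,dx\ge\int_B(u^\sharp)^2\,\de_sW\,dy$.

For a.e.\ $\tau\in\,]0,M[$ set
\[
L(\tau)=P(\{u>\tau\};\Omega),\qquad G(\tau)=\int_{\{u=\tau\}}|\nabla u|\,d\Hn,\qquad S(\tau)=\int_{\de_e\{u>\tau\}}\sigma\,d\Hn .
\]
By Sard's theorem, $L(\tau)=\Hn(\{x\in\Omega:u(x)=\tau\})$ for a.e.\ $\tau$. We test \eqref{weak} with $\min\{(u-\tau)^+/\delta,1\}$ and let $\delta\to0$. This gives
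\[
\int_{\{u>\tau\}}Hu\,dx=G(\tau)+\int_{\de_e\{u>\tau\}}\sigma u\,d\Hn\qquad\text{for a.e. }\tau .
\]
The function $\psi$ is absolutely continuous and nondecreasing, and $\psi(0)=0$. Multiplying by $\psi'$ and integrating, we obtain
\begin{equation}\label{diss}
\int_\Omega\psi(u)Hu\,dx=\int_0^M\psi'G\,d\tau+\int_{\de\Omega}\sigma u\psi(u)\,d\Hn=\int_0^M\big(\psi'G+(\tau\psi)'S\big)\,d\tau .
\end{equation}

In expressions involving $\tau$ we now evaluate $W$, $a$, $b$ and $A$ at $r=\rho(\tau)$. By \eqref{ab},
\[
\psi'=W\big(1+(b-a)\tau|\rho'|\big),\qquad(\tau\psi)'\ge2\tau W .
\]
We use two lower bounds for $G$. Integrating $|\nabla u|\ge2a\tau-a^2\tau^2/|\nabla u|$ over $\{u=\tau\}$ and using \eqref{rho}, we get
\[
G\ge2a\tau L-a^2\tau^2A|\rho'| .
\]
The Cauchy--Schwarz inequality and \eqref{rho} give
\[
|\rho'|\,G\ge\frac{L^2}{A}\ge2L-A .
\]
Since $b-a\ge0$, it follows that
\begin{align*}
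\psi'G+(\tau\psi)'S
&\ge W\Big(2a\tau L-a^2\tau^2A|\rho'|+(b-a)\tau(2L-A)+2\tau S\Big)\\
&=W\Big(2\tau\,(S+bL-bA)+(a+b)\tau A-a^2\tau^2A|\rho'|\Big).
\end{align*}
Now $0\le b\le\beta\rho(\tau)/R$ by \eqref{ab}, so \eqref{weight2} with $E=\{u>\tau\}$ gives $S+bL-bA\ge0$. We drop this term and insert the rest in \eqref{diss}. Applying \eqref{layer} with $p=2$ and $X=(a+b)W$, together with \eqref{equi}, we arrive at
\[
2\int_\Omega\psi(u)Hu\,dx\ge\int_B(u^\sharp)^2\Big(D\big((a+b)W\big)-2a^2W\Big)\,dy .
\]
By \eqref{Ws}, this is Claim 3.

\medskip

Claims 2 and 3 give $F'(s)\le0$, which proves \eqref{general}. The last assertion of the theorem is the case $f=1$.
\end{proof}

\section{\bf Estimates on $Q(t;\sigma,\Omega)$ and $\ell_1(\sigma,\Omega)$}\label{sec-est}

\subsection{A lower bound on the ball}
The next estimate shows that a constant coefficient cools the ball fastest. It is the parabolic counterpart of \cite[Rem.~3.1]{DGK}.

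\begin{prop}\label{prop-ball}
Let $\beta>0$, and let $0\le\sigma\in L^1(\de B)$ have mean value $\bar\sigma\le\beta$. Then for all $T>0$,
\[
Q(T;\sigma,B)\ge Q(T;\beta,B)\,\exp\Big(\frac nR\,e^{-\beta R}(\beta-\bar\sigma)\,T\Big).
\]
\end{prop}

\begin{proof}
By truncation we may assume that $\sigma$ is bounded. Comparison with a larger constant coefficient shows that $u(s)=e^{-sH_\sigma}1$ is bounded away from zero for $0\le s\le T$. Put
\[
w(s)=v(T-s),\qquad z=\log(u/v),\qquad Z(s)=\int_Bvwz\,dy .
\]
We have $\de_s(vw)=\operatorname{div}(w\nabla v-v\nabla w)$, and this vector field vanishes on $\de B$. In particular $\int_Bvw\,dy=Q_0:=Q(T;\beta,B)$ for all $s$. Testing the equation for $u$ with $vw/u$, and the equation for $v$ with $w$, we find
\[
\int_Bvw\,\de_sz\,dy=\int_B\Big(vw|\nabla z|^2+(w\nabla v-v\nabla w)\cdot\nabla z\Big)dy+\int_{\de B}(\beta-\sigma)vw\,d\Hn .
\]
Consequently
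\[
Z'(s)=\int_Bvw|\nabla z|^2\,dy+(\beta-\bar\sigma)\,P(B)\,(vw)(s,R).
\]
By Lemma \ref{lem-rad}, $(vw)(s,R)\ge e^{-\beta R}(vw)(s,0)\ge e^{-\beta R}Q_0/|B|$. Since $Z(0)=0$, Jensen's inequality yields
\[
\frac nR\,e^{-\beta R}(\beta-\bar\sigma)\,T\,Q_0\le Z(T)=\int_Bv(T)\log\frac{u(T)}{v(T)}\,dy\le Q_0\log\frac{Q(T;\sigma,B)}{Q_0}. \qedhere
\]
\end{proof}

\subsection{Upper bounds for the heat content}

\begin{theo}\label{thm-const}
Let $\beta>0$ be a constant, and let $c_n$ be as in Lemma \ref{lem-theta}. Then for all $t>0$,
\begin{equation}\label{stab}
Q(t;\beta,\Omega)\ \le\ Q\big(t;(1+c_n\alpha(\Omega)^2)\beta,B\big)\ \le\ e^{-C\alpha(\Omega)^2\,t}\,Q(t;\beta,B),
\end{equation}
where $C=nc_n\beta e^{-2\beta R}/R$. In particular \eqref{main1} holds, and equality for one value of $t>0$ implies that $\Omega$ is a ball.
\end{theo}

\begin{proof}
Let $\beta'=\beta/\theta$, so that $\beta\le\beta'\le2\beta$. The first inequality is Theorem \ref{thm-comp} with parameter $\beta'$ and weight $\eta=\theta$. The second is Proposition \ref{prop-ball} with parameter $\beta'$ and $\sigma=\beta$. Equality in \eqref{main1} forces $\alpha(\Omega)=0$, and a Lipschitz open set with zero asymmetry is a ball.
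\end{proof}

\begin{cor}\label{cor-tors}
Let $\beta>0$, $k>0$ and $\lambda\ge0$. Among bounded Lipschitz open sets of given volume, the balls are the only maximizers of $\int_\Omega(H_\beta+\lambda)^{-k}1\,dx$.
\end{cor}

\begin{proof}
This quantity equals $\Gamma(k)^{-1}\int_0^\infty t^{k-1}e^{-\lambda t}Q(t;\beta,\Omega)\,dt$.
\end{proof}

The case $k=1$, $\lambda=0$ is the Saint-Venant inequality of \cite{BG}. Likewise, for $p=2$, \eqref{limits} and \eqref{stab} give $\ell_1(\beta,\Omega)\ge\ell_1(\beta,B)+C\alpha(\Omega)^2$, the quantitative inequality of \cite{BFNT}. We next prescribe the mass of the coefficient instead of its value.

\begin{theo}\label{thm-mass}
Let $m>0$ and $\beta=m/P(B)$. There is $\sigma\in\Sigma_m(\de\Omega)$ with $\sigma\le\beta$ such that for all $t>0$,
\[
Q(t;\sigma,\Omega)\le Q(t;\beta,B)=\min_{\tilde\sigma\in\Sigma_m(\de B)}Q(t;\tilde\sigma,B).
\]
Hence, for every $t>0$, the ball maximizes $\inf_{\sigma\in\Sigma_m(\de\Omega)}Q(t;\sigma,\Omega)$ at given volume.
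\end{theo}

\begin{proof}
Take $\sigma=\beta\eta$ with $\eta$ from Theorem \ref{thm-weight}, and apply Theorem \ref{thm-comp} and Proposition \ref{prop-ball}.
\end{proof}

\begin{rem}
The first limit in \eqref{limits} shows that both theorems are sharp. A bounded coefficient of mass less than $\beta P(B)$ violates $Q(t;\sigma,\Omega)\le Q(t;\beta,B)$ for small $t$. If the first inequality in \eqref{stab} held with $c\,\alpha(\Omega)^\gamma$ in place of $c_n\alpha(\Omega)^2$, we would get $P(\Omega)\ge(1+c\,\alpha(\Omega)^\gamma)P(B)$. For $c>0$ and $\gamma<2$ this fails for ellipsoids close to the ball.
\end{rem}

\subsection{A lower bound for $\ell_1(\sigma,\Omega)$}
Isoperimetric weights do not depend on $p$. Combining them with Bossel's level set method, extended to the $p$-Laplacian in \cite{BD,DF}, we obtain the second half of \eqref{main2}.

\begin{theo}\label{thm-p}
Let $\eta$ be an isoperimetric weight. Then $\ell_1(\beta\eta,\Omega)\ge\ell_1(\beta,B)$ for all $\beta>0$ and all $p>1$.
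\end{theo}

\begin{proof}
Let $\ell=\ell_1(\beta,B)>0$ and $p'=p/(p-1)$. The positive first eigenfunction $z$ of $B$ is unique up to a factor \cite[Prop.~2.1]{DGK}, hence radial. It satisfies
\[
r^{n-1}(-z'(r))^{p-1}=\ell\int_0^r\xi^{n-1}z(\xi)^{p-1}\,d\xi,\qquad(-z'(R))^{p-1}=\beta z(R)^{p-1}.
\]
In particular $z(R)>0$. The function $j=(-z'/z)^{p-1}$ belongs to $C^1([0,R])$, and
\[
Dj=\ell+(p-1)j^{p'},\qquad j(0)=0,\quad j'(0)=\frac\ell n,\quad j(R)=\beta .
\]
If $j'>0$ on $[0,r[$, then $Dj$ is strictly increasing there. Its mean value $nj(r)/r$ over $B_r$ is then less than $Dj(r)$, which means that $j'(r)>j(r)/r>0$. So $j'$ has no first zero, and both $j$ and $j/r$ are increasing. In particular $j(r)\le\beta r/R$.

Let $0\le u\in W^{1,p}(\Omega)$, $\rho=\rho_u$ and $\sigma=\beta\eta$. By Young's inequality,
\[
|\nabla u|^p\ge p\,j(\rho(u))\,u^{p-1}|\nabla u|-(p-1)\,j(\rho(u))^{p'}u^p .
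\]
With $L$ and $S$ defined as in the proof of Theorem \ref{thm-comp}, the coarea formula, \eqref{weight2} and \eqref{layer} give
\begin{align*}
\int_\Omega p\,j(\rho(u))u^{p-1}|\nabla u|\,dx+\int_{\de\Omega}\sigma u^p\,d\Hn
&=\int_0^\infty p\,\tau^{p-1}\big(j(\rho)L+S\big)\,d\tau\\
&\ge\int_B(u^\sharp)^p\big(\ell+(p-1)j^{p'}\big)\,dy .
\end{align*}
Since $\rho(u^\sharp(y))\le|y|$ and $j$ is increasing, $\int_\Omega j(\rho(u))^{p'}u^p\,dx\le\int_Bj^{p'}(u^\sharp)^p\,dy$. Therefore the numerator in \eqref{ell} is at least $\ell\int_\Omega u^p\,dx$.
\end{proof}

\begin{rem}
Let $\Lambda(m,\Omega)=\sup_{\sigma\in\Sigma_m(\de\Omega)}\ell_1(\sigma,\Omega)$, as in \cite{DGK}. Theorems \ref{thm-weight} and \ref{thm-p}, with \cite[Rem.~3.1]{DGK}, give $\Lambda(m,\Omega)\ge\Lambda(m,B)$. For smooth domains this inequality alone also follows from \cite[Thm.~3.1]{DGK} by Schwarz symmetrization. What is new is that one coefficient serves for every $p$ and is bounded by $m/P(B)$, so that the same statement also implies the Faber--Krahn inequality of \cite{BD,DF}.
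\end{rem}

\begin{rem}
Theorem \ref{thm-comp} uses the linearity of the heat equation, and we make no claim about the parabolic problem for $p\ne2$. Nor does it decide whether the ball maximizes $\|u(t)\|_{L^q(\Omega)}$ for exponents other than $q=1,2$.
\end{rem}

\end{document}
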